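\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\Spec}{\mathrm{Spec}\,}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{theorem}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\begin{document}
\title{Quantization of Poisson subvarieties: logarithmic case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A Poisson ideal need not lift to an ideal in a deformation quantization. We show that it does lift, for a suitable quantization, if it is a multiplier ideal of a Poisson ideal $\fa$ with $\{\fa,\fa\}\subset\fa^2$. There is no assumption on the rank of the Poisson structure or on the singularities of $\fa$. More generally, we attach a completely prime ideal to every boundary divisor of a birational model on which the Poisson structure is logarithmic. As an application, we give a birational criterion for all noncommutative projective spaces in a component of the deformation space to have a curve of point modules.
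\end{abstract}
\maketitle

\section*{Introduction}

Melani and Safronov define $n$-shifted coisotropic structures in \cite{MS1} and quantize them for $n\geq 2$ in \cite{MS2}. They also identify Poisson morphisms with coisotropic structures on graphs. This paper concerns the case $n=0$, where quantization is obstructed, and the basic example of a Poisson morphism, the inclusion of a Poisson subscheme. We show that each of the following subschemes of a smooth affine Poisson variety can be quantized together with the ambient variety:
\begin{itemize}
\item The subscheme defined by the multiplier ideal of an effective $\Q$-divisor with Poisson support.

\item The subscheme defined by a multiplier ideal of any collection of Casimir functions.

\item A smooth Poisson subvariety whose conormal Lie algebra is abelian.
\end{itemize}

\subsection*{Classical setting}

Let $X$ be a smooth complex affine Poisson variety and $I\subset\cO(X)$ a Poisson ideal. By Kontsevich's theorem \cite{Ko1,Ko2} the algebra $\cO(X)$ has a quantization $\cA$. One would like to find a two-sided ideal in $\cA$ whose quotient is a flat deformation of $\cO(X)/I$.

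For a smooth subvariety, Cattaneo and Felder \cite{CF} construct a quantization up to a curvature term, known as the anomaly. Willwacher \cite{Wi} has shown that the obstruction is present even for a point: evaluation at a zero of a Poisson structure need not deform to a character of the Kontsevich star product. For a singular subscheme the construction of \cite{CF} is not available.

\subsection*{Logarithmic modifications}

Our hypothesis on $I$ is birational. A \emph{logarithmic modification} of $X$ is a projective birational morphism $X_1\to X$ together with a divisor $D_1\subset X_1$ which contains the exceptional locus and along which the Poisson bivector is logarithmic. The variety $X_1$ is only required to be normal. We call the images in $X$ of the components of $D_1$ the \emph{centers} of the modification.

For instance, suppose an ideal $\fa$ satisfies
\[\{\fa,\cO_X\}\subset\fa,\qquad \{\fa,\fa\}\subset\fa^2.\]
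Then its normalized blow-up is a logarithmic modification. For a smooth subvariety this goes back to Polishchuk \cite{Po}.

The first main result of the paper is the following (Theorem \ref{thm:main}).

\begin{theorem}
Let $X$ be a smooth quasi-projective Poisson variety with $\rH^2(X,\cO_X)=0$ and let $(X_1,D_1)$ be a logarithmic modification. Then $X$ has a quantization $\cA$ with the following properties:
\begin{enumerate}
\item Every multiplier ideal $\cJ(\fa_1^{c_1}\cdots\fa_r^{c_r})$, where the $\fa_j$ pull back to ideals of Cartier divisors supported on $D_1$, lifts to a two-sided ideal of $\cA$ with flat quotient.
\item Every center is the support of the quotient of $\cA$ by a completely prime ideal not containing $\hbar$.
\end{enumerate}
\end{theorem}

The quantization $\cA$ is constructed from the modification. We do not compare it with Kontsevich's.

\subsection*{Noncommutative projective spaces}

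Bondal \cite{Bo} studied graded deformations of $\C[x_0,\dots,x_n]$ through their quadratic Poisson brackets. He conjectured lower bounds for the dimensions of Poisson degeneracy loci on Fano manifolds, see \cite{Po,GP,DPPT2}. The lowest of these bounds says that the Poisson structure vanishes along a curve.

The noncommutative counterpart of a zero is a point module in the sense of Artin, Tate and Van den Bergh \cite{ATV}. One thus expects every flat deformation of the polynomial ring to have a curve of point modules. This has been observed in explicit families, for instance in \cite{ATV,OF,Py}.

Our second main result reduces this expectation to a question in birational geometry, and answers the question for a class of brackets of arbitrary rank (Theorems \ref{thm:components} and \ref{thm:CY}).

\begin{theorem}
Let $\cP_0$ be an irreducible component of the variety of quadratic Poisson brackets on $\C^{n+1}$, where $n\geq 2$. Suppose that for a Zariski dense set of brackets in $\cP_0$ one of the following holds:
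\begin{enumerate}
\item Some graded logarithmic modification of $\bP^n$ has a center of dimension one.
\item Some form of degree $n+1$ generates a Poisson ideal and defines a log canonical pair of coregularity at most one.
\end{enumerate}
Then every deformation of $\C[x_0,\dots,x_n]$ belonging to $\cP_0$ has a point scheme of positive dimension.
\end{theorem}

We do not prove that condition (1) holds on every component, so the general statement about point modules is not settled here.

\subsection*{Minimal models and root stacks}

The proof of the first theorem has three steps.

A resolution of $X_1$ is of no use, since the bivector acquires poles on it. We show instead that dlt and terminal models of $X_1$ are again logarithmic modifications. This uses the generic semipositivity theorem of Campana and P\u{a}un \cite{CP} and the extension theorem of Greb, Kebekus, Kov\'acs and Peternell \cite{GKKP}.

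Away from codimension $4$, a terminal variety is the coarse space of a local complete intersection stack. Such stacks have been quantized by Pridham \cite{Pr}, and codimension $4$ is exactly what is needed to push the quantization down to $X$. Pushing quantizations forward from a terminal model is a familiar device for symplectic singularities, see \cite{Lo}.

Pridham's theorem says nothing about ideals. To obtain them, we take square roots of the boundary divisors before quantizing. Each divisor becomes the fixed locus of a reflection, and such a fixed locus survives in every equivariant deformation.

\section{Basic definitions}

We work over $\C$. Varieties are irreducible and quasi-projective.

\subsection{Quantizations}

A sheaf $\cF^\hbar$ of $\C[[\hbar]]$-modules is a \emph{deformation} of a sheaf $\cF$ if it is $\hbar$-adically complete, has no $\hbar$-torsion, and $\cF^\hbar/\hbar=\cF$. Lifting sections order by order, we get the following statement.

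\begin{lm}\label{lm:lift}
The module $\rH^0(\cF^\hbar)$ is complete and torsion-free, and the map $\rH^0(\cF^\hbar)/\hbar\to\rH^0(\cF)$ is injective. This map is bijective if $\rH^1(\cF)=0$.
\end{lm}

\begin{defn}
A \emph{quantization} of a Poisson variety or Deligne--Mumford stack is a sheaf of $\C[[\hbar]]$-algebras which is a deformation of $\cO$ and satisfies $[a,b]=\hbar\{a,b\}$ modulo $\hbar^2$.
\end{defn}

A Poisson bracket on a possibly singular algebra is a $0$-shifted Poisson structure. By the comparison of $\bP_1$-structures with polyvectors (\cite{Me}, \cite[Theorem 4.5]{MS1}) it gives a Maurer--Cartan element in the derived polyvector fields. Pridham quantizes such elements whenever the cotangent complex is perfect. We need the following case of his result.

\begin{thm}[\cite{Pr}]\label{thm:pridham}
Let $\cM$ be a Poisson Deligne--Mumford stack of finite type which is a local complete intersection. Then $\cO_\cM$ has a deformation to a stack of $\C[[\hbar]]$-algebroids inducing the given bracket.
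\end{thm}

The obstructions to lifting the tautological object of the algebroid $\cO_\cM$ lie in $\rH^2(\cM,\cO)$. If this group vanishes, the endomorphisms of a lift form a quantization of $\cM$.

\subsection{Logarithmic modifications}

Let $F$ be a prime divisor on a normal variety. Choose coordinates $x,y_1,y_2,\dots$ at a general point of $F$ with $F=\{x=0\}$. A rational polyvector field is \emph{logarithmic along $F$} if its coefficients in the frame built from $x\partial_x,\partial_{y_1},\partial_{y_2},\dots$ are regular there. This property can be checked after a finite cover, since the frame pulls back to a frame of the same kind.

\begin{defn}
A \emph{logarithmic modification} of a smooth Poisson variety $(X,\pi)$ is a pair $(X_1,D_1)$ consisting of:
\begin{itemize}
\item A normal variety $X_1$ with a projective birational morphism to $X$.
\item A reduced divisor $D_1\subset X_1$ containing all exceptional divisors, such that $\pi$ is logarithmic along every component of $D_1$.
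\end{itemize}
A \emph{center} is the image in $X$ of a component of $D_1$.
\end{defn}

Since $X$ is smooth, the exceptional locus is a divisor. Thus $X_1\setminus D_1$ is an open subset of $X$, and in particular it is smooth.

\begin{defn}
A nonzero ideal $\fa$ on a Poisson variety is \emph{logarithmic} if $\{\fa,\cO\}\subset\fa$ and $\{\fa,\fa\}\subset\fa^2$.
\end{defn}

Examples are locally principal Poisson ideals, ideals generated by Casimir functions, and ideals of smooth Poisson subvarieties with abelian conormal Lie algebra.

\begin{lm}\label{lm:blowup}
Let $\fa$ be a logarithmic ideal on a normal Poisson variety and let $F$ be a component of the divisor of $\fa$ on its normalized blow-up. Then $\pi$ is logarithmic along $F$, and so is every vector field preserving $\fa$.
\end{lm}
\begin{proof}
The Rees algebra $\bigoplus\fa^j$ has a Poisson bracket of degree zero. So the blow-up is Poisson, and $\{a,-\}/a$ is a regular derivation wherever $a\in\fa$ generates $\fa$.

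Derivations extend to the normalization by Seidenberg's theorem, and so do Poisson brackets \cite{Ka}. Hence $(a)$ is a Poisson ideal on the normalization. A derivation preserving an ideal preserves its minimal primes, so all Hamiltonian vector fields are tangent to $F$. This means that $\pi$ is logarithmic along $F$. The same argument applies to a vector field preserving $\fa$.
\end{proof}

\subsection{Birational geometry}\label{sect:birational}

Our terminology for singularities of pairs is that of \cite{KM,Kol}. We will use the following results.

\begin{enumerate}
\item[(B1)] A normal variety $X_1$ with a reduced divisor $D_1$ has a \emph{dlt modification} \cite[Theorem 1.34]{Kol}. This is a projective birational morphism $X_2\to X_1$ such that $(X_2,E)$ is $\Q$-factorial dlt and $K_{X_2}+E$ is nef over $X_1$. Here $E$ is the sum of the strict transform of $D_1$ and all exceptional divisors. The morphism is crepant if $(X_1,D_1)$ is log canonical.

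\item[(B2)] A klt variety has a $\Q$-factorial \emph{terminalization}, which extracts exactly the exceptional divisors of discrepancy at most $0$ \cite[Corollary 1.4.3]{BCHM}.

\item[(B3)] A \emph{stratum} of a dlt pair $(X_2,E)$ is $X_2$ itself or a component of an intersection of components of $E$. Strata are normal, and they are dlt with respect to the different. If $X_2$ is projective and $K_{X_2}+E\sim 0$, all minimal strata are birational to each other \cite[Theorems 4.16, 4.19 and 4.40]{Kol}.

\item[(B4)] A klt variety has rational singularities, and the sheaf of any $\Q$-Cartier Weil divisor on it is Cohen--Macaulay \cite[Theorem 5.22 and Corollary 5.25]{KM}. So removing a closed subset of codimension $c$ does not change the cohomology of such a sheaf in degrees at most $c-2$.

\item[(B5)] A logarithmic form on the normal crossing locus of a log canonical pair has at most logarithmic poles on a log resolution. A form on the smooth locus of a klt variety is regular on a resolution \cite[Theorems 1.4 and 1.5]{GKKP}.

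\item[(B6)] Let $(\Phi,\Delta)$ be a projective log canonical pair with $K_\Phi+\Delta$ pseudo-effective. Then, on an adapted cover, all Harder--Narasimhan slopes of its orbifold cotangent sheaf are non-negative for any polarization of $\Phi$ \cite[Theorem 2.1]{CP}.

\item[(B7)] Gorenstein terminal threefolds have hypersurface singularities (Reid, see \cite[Section 5.3]{KM}). By taking general hyperplane sections, a Gorenstein terminal variety is a local complete intersection outside a closed subset of codimension at least $4$.
\end{enumerate}

\section{Minimal models}

In this section we show that a logarithmic modification can be replaced by one with mild singularities. We then construct further centers inside the strata.

\subsection{Dlt and terminal models}

Fix a logarithmic modification $(X_1,D_1)$ of $X$. Let $(X_2,E)$ be its dlt modification and let $\mu\colon X_3\to X_2$ be a terminalization. Denote by $D\subset X_3$ the sum of the strict transform of $E$ and all $\mu$-exceptional divisors.

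\begin{prop}\label{prop:models}
Let $\xi$ be a polyvector field on an open subset of $X$. If $\xi$ is logarithmic along $D_1$ over this subset, then it is logarithmic along $E$ and along $D$ over it. In particular, $(X_2,E)$ and $(X_3,D)$ are logarithmic modifications.
\end{prop}
\begin{proof}
We may replace $X$ by the open subset. Let $p$ be the degree of $\xi$.

\emph{The dlt model.} Let $P$ be the polar divisor of $\xi$ as a section of $\wedge^pT_{X_2}(-\log E)$. It is exceptional over $X_1$. Suppose that $P\neq 0$, and let $d$ be the largest dimension of the image in $X_1$ of a component of $P$.

Cut $X_2$ by the preimages of $d$ general hyperplane sections of $X_1$, and then by general very ample divisors, to obtain a normal surface. On this surface $P$ is a nonzero effective divisor which is contracted to points, so its square is negative. Hence $P\cdot C<0$ for one of its components $C$. By construction, $C$ is a general complete intersection curve in a component $\Phi$ of a general fiber of $P_0\to X_1$, where $P_0$ is a component of $P$.

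Outside a subset of codimension $3$ the pair $(X_2,E)$ is an orbifold with normal crossing boundary, and $C$ avoids this subset. There the restriction of $\Omega^1_{X_2}(\log E)$ to $\Phi$ has a filtration with three graded pieces:
\begin{itemize}
\item The conormal bundle of the fiber $\Phi\subset P_0$, which is trivial.
\item The orbifold cotangent bundle of $\Phi$ with its different.
\item A trivial line bundle, given by the residue along $P_0$.
\end{itemize}

The log canonical class of $\Phi$ is the restriction of $K_{X_2}+E$, so it is nef. By (B6) all three pieces have non-negative slopes on an adapted cover of $\Phi$. In characteristic zero the same then holds for the restriction of $\Omega^p_{X_2}(\log E)$. But $\xi$ gives a nonzero map from this sheaf to $\cO(P)|_\Phi$, which has negative degree. This is a contradiction.

\emph{The terminal model.} Let $F$ be a $\mu$-exceptional divisor. Its discrepancy over $X_2$ is at most $0$ and $X_2\setminus E$ is smooth, so $\mu(F)\subset E$. Therefore the log discrepancy $a$ of $F$ with respect to $(X_2,E)$ satisfies $a<1$.

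Take a local index one cover for $K_{X_2}+E$, and let $\Omega$ be a generator of its log canonical sheaf. Let $F'$ be a divisor over the cover which lies above $F$, with ramification index $e$. In a logarithmic frame $\Omega$ vanishes to order $ea$ along $F'$, whereas $\iota_\xi\Omega$ is regular by (B5).

So the coefficients of $\xi$ in a logarithmic frame along $F$ have order at least $-ea>-e$ along $F'$. These orders are multiples of $e$, hence they are non-negative.
\end{proof}

\subsection{Centers inside strata}\label{sect:strata}

Let $S$ be a stratum of $(X_2,E)$ and let $E_1,\dots,E_s$ be the components of $E$ containing it. Hamiltonian vector fields preserve all strata, so $S$ is a Poisson subvariety.

Choose $m$ such that all $mE_i$ are Cartier, with local equations $y_i$, and put
\[Z_i=\frac{\{y_i,-\}}{m\,y_i}.\]
These are local Poisson vector fields which are logarithmic along $E$. They are well-defined up to $\cO$-linear combinations of Hamiltonian vector fields.

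\begin{lm}\label{lm:strata}
Let $\mathfrak{k}\subset\cO_S$ be an ideal which is locally generated by Casimir functions of $S$ and is preserved by the $Z_i$. Assume that $V(\mathfrak{k})\neq X_2$. Then there is a logarithmic modification dominating $X_2$ on which a union of boundary components has image $V(\mathfrak{k})$. A vector field which is logarithmic along $E$ and preserves $\mathfrak{k}$ is logarithmic along its boundary.
\end{lm}
\begin{proof}
Let $\mathfrak{b}\subset\cO_{X_2}$ be the preimage of $\mathfrak{k}$. We take the normalized blow-up of
\[\mathfrak{c}=\mathfrak{b}^{2m}+\sum_{i=1}^s\cO(-mE_i).\]
We need to check the logarithmic property along the components of the divisor of $\mathfrak{c}$. This may be done on a local cover of $X_2$, \'etale in codimension one, on which each $E_i$ has an equation $z_i$.

The cover is Cohen--Macaulay, so the generically reduced ideal $(z_1,\dots,z_s)$ is reduced. Let $g_l$ be lifts of Casimir generators of $\mathfrak{k}$. Give $g_l$ weight $1$ and $z_i$ weight $2$, and let $W^j$ be the ideal generated by the monomials of weight at least $j$. The assumptions give
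\[\{g_l,\cO\}\subset (z_1,\dots,z_s),\qquad \{z_i,\cO\}\subset(z_i),\]
\[\{z_i,g_l\}\in z_iW^1,\qquad \{z_i,z_j\}\in(z_iz_j).\]
By the Leibniz rule $\{W^i,W^j\}\subset W^{i+j}$.

For sufficiently divisible $N$ we have $W^{2N}=(W^N)^2$, so $W^N$ is a logarithmic ideal. It has the same normalized blow-up as $\mathfrak{c}$, because $(g_l^{2m},z_i^m)\subset\mathfrak{c}\subset W^{2m}$. A vector field as in the statement preserves $W^N$. We conclude by Lemma \ref{lm:blowup}.
\end{proof}

\begin{remark}\label{rmk:lc}
Taking $\mathfrak{k}=0$, we see that the image of a proper stratum is a center of some logarithmic modification. This applies to every log canonical center of a log canonical pair $(X,\Delta)$, where $\Delta$ is an effective $\Q$-divisor with Poisson support. Indeed, take $(X_1,D_1)=(X,\Delta_{\mathrm{red}})$. The crepant pullback of $\Delta$ to $X_2$ is at most $E$, so its log canonical centers are strata.
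\end{remark}

\section{Quantization of ideals}

\subsection{Statement}

Let $\fa_1,\dots,\fa_r$ be nonzero ideals on a smooth variety $X$ and let $c_j\geq 0$ be rational numbers. The multiplier ideal $\cJ(\fa_1^{c_1}\cdots\fa_r^{c_r})$ consists of the functions $g$ such that
\[\mathrm{ord}_F(g)+A_X(F)>\sum_jc_j\,\mathrm{ord}_F(\fa_j)\]
for every prime divisor $F$ over $X$. Here $A_X$ is the log discrepancy.

\begin{thm}\label{thm:main}
Let $X$ be a smooth Poisson variety with $\rH^2(X,\cO_X)=0$ and let $(X_1,D_1)$ be a logarithmic modification. Then $X$ has a quantization $\cA$ with the following properties.
\begin{enumerate}
\item Suppose each $\fa_j\cO_{X_1}$ is the ideal of a Cartier divisor supported on $D_1$, and let $\cJ=\cJ(\fa_1^{c_1}\cdots\fa_r^{c_r})$. Then there is a two-sided ideal $\cJ^\hbar\subset\cA$ such that $\cA/\cJ^\hbar$ is a deformation of $\cO_X/\cJ$.

\item Let $Y$ be a center. Then there is a two-sided ideal $P_Y\subset\cA$ with the following property. For every affine open set $V$ meeting $Y$, the algebra $\cA(V)/P_Y(V)$ is a domain, it is flat over $\C[[\hbar]]$, and its reduction modulo $\hbar$ has support $Y\cap V$.
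\end{enumerate}
\end{thm}

By Lemma \ref{lm:blowup}, part (1) applies to all multiplier ideals of a logarithmic ideal. By Remark \ref{rmk:lc}, part (2) applies to log canonical centers.

\begin{cor}
Let $X$ be a smooth affine Poisson variety and $Y\subset X$ a smooth Poisson subvariety whose ideal satisfies $\{I,I\}\subset I^2$. Then $\cO(X)\to\cO(Y)$ lifts to a surjection of quantizations.
\end{cor}
\begin{proof}
We have $I=\cJ(I^c)$, where $c$ is the codimension of $Y$.
\end{proof}

\subsection{The root stack}\label{sect:root}

Let $(X_3,D)$ be a $\Q$-factorial terminal logarithmic modification of $X$ and let $F_1,\dots,F_\ell$ be the components of $D$. We keep the assumption $\rH^2(X,\cO_X)=0$. Consider the stack
\[\Big[\Spec\bigoplus_{b_0,\dots,b_\ell\in\mathbb{Z}}\cO_{X_3}\big(b_0K_{X_3}+\textstyle\sum b_iF_i\big)\Big/\mathbb{G}_m^{\ell+1}\Big].\]
It is a Deligne--Mumford stack with coarse space $X_3$. Its charts $\Spec R$ are finite covers of open subsets of $X_3$, \'etale in codimension one, on which $K_{X_3}$ and all $F_i$ are Cartier.

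These charts are Gorenstein and terminal. Let $M\subset X_3$ be the open subset over which they are local complete intersections. It contains the smooth locus, and by (B7) its complement has codimension at least $4$.

We define $\cM$ by restricting this stack to $M$ and taking a square root of each $F_i$. Thus $\cM$ has charts
\[R'=R[u_1,\dots,u_\ell]/(u_i^2-z_i),\]
where $z_i$ is an equation of $F_i$. The group $\mu_2^\ell$ acts on such a chart over $\cM$ by changing the signs of the $u_i$.

\begin{lm}\label{lm:stack}
The stack $\cM$ is Poisson and has a quantization $\cO^\hbar$.
\end{lm}
\begin{proof}
The ring $R$ is normal and $\pi$ is logarithmic along $D$. So $R$ is Poisson, $\{z_i,R\}\subset z_iR$ and $\{z_i,z_j\}\in z_iz_jR$. The formulas
\[\{u_i,g\}=\frac{u_i}{2}\,\frac{\{z_i,g\}}{z_i},\qquad \{u_i,u_j\}=\frac{u_iu_j}{4}\,\frac{\{z_i,z_j\}}{z_iz_j}\]
show that the bracket is regular on $R'$.

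The stack $\cM$ is a local complete intersection with coarse space $M$. By (B4)
\[\rH^2(\cM,\cO)=\rH^2(M,\cO)=\rH^2(X_3,\cO)=\rH^2(X,\cO)=0.\]
Now apply Theorem \ref{thm:pridham}.
\end{proof}

The next statement holds for any quantization of $\cM$.

\begin{prop}\label{prop:reflection}
There are pairwise commuting invertible two-sided ideals $\cI_i\subset\cO^\hbar$ such that $\cI_i$ is locally generated, as a left ideal and as a right ideal, by a lift of $u_i$.
\end{prop}
\begin{proof}
The group $\mu_2^\ell$ acts on the sections of $\cO^\hbar$ over a chart. These sections are therefore graded by $(\mathbb{Z}/2)^\ell$, compatibly with the grading of $R'$. Choose a homogeneous lift $\tilde u_i$ of each $u_i$.

Every graded piece of $R'$ is a free $R$-module generated by a square-free monomial in the $u_i$. By completeness, the corresponding piece of $\cO^\hbar$ is freely generated over the part of degree zero by the same monomial in the $\tilde u_i$. This holds on either side, and for any order of the factors.

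It follows that $\tilde u_i\cO^\hbar=\cO^\hbar\tilde u_i$, and that $\tilde u_i\tilde u_j$ and $\tilde u_j\tilde u_i$ differ by a unit. The ideal $\tilde u_i\cO^\hbar$ is generated by all sections which are odd for the $i$-th involution. So it does not depend on any choices, and these ideals glue to $\cI_i$.
\end{proof}

For an integral divisor $G=\sum b_iF_i$ we put
\[\cO^\hbar(-G)=\prod_i\cI_i^{2b_i}.\]
Negative powers are taken inside the direct image of $\cO^\hbar$ from the complement of $D$. The bimodule $\cO^\hbar(-G)$ is a deformation of a line bundle on $\cM$ whose direct image on $M$ is $\cO_M(-G)$.

\subsection{Proof of Theorem \ref{thm:main}}

Choose $X_3\to X_2\to X_1$ as in Proposition \ref{prop:models} and construct $\cO^\hbar$ as in Section \ref{sect:root}. Let $\cA$ be its direct image on $X$.

For an affine open set $V\subset X$, we indicate preimages of $V$ by a subscript. By (B4) we have $\rH^0(\cM_V,\cO)=\cO(V)$ and $\rH^1(\cM_V,\cO)=0$. So $\cA$ is a quantization of $X$ by Lemma \ref{lm:lift}.

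\emph{Multiplier ideals.} For $i=2,3$ let $\Gamma_i=\sum c_j\,\mathrm{div}(\fa_j\cO_{X_i})$ and
\[B_i=\Gamma_i-K_{X_i/X}.\]
The divisors $B_2$ and $B_3$ are supported on $E$ and $D$ respectively, and $K_{X_3}+B_3=\mu^*(K_{X_2}+B_2)$.

A rational function $g$ is a local section of $\cO(-\lfloor B_2\rfloor)$ if and only if all coefficients of $B_2-\mathrm{div}(g)$ are less than $1$. In that case $B_2-\mathrm{div}(g)\leq(1-\epsilon)E$ for some $\epsilon>0$. The pair $(X_2,(1-\epsilon)E)$ is klt, so all log discrepancies of $B_2-\mathrm{div}(g)$ are positive. This proves that
\begin{equation}\label{eq:multiplier}
\mu_*\cO(-\lfloor B_3\rfloor)=\cO(-\lfloor B_2\rfloor),\qquad \rH^0(X_{2,V},\cO(-\lfloor B_2\rfloor))=\cJ(V).
\end{equation}

Let $X_2'\subset X_2$ be the largest open subset over which $X_3$ is smooth and $(X_3,D)$ is log canonical. Its complement has codimension at least $3$. Indeed, a singular point of codimension $2$ lies on $E$, and over it $\mu$ is the minimal resolution of a dlt surface germ. By \cite[Theorem 4.15]{KM} the boundary of this resolution has normal crossings.

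Let $M'=\mu^{-1}(X_2')\subset M$ and let $\cM'\subset\cM$ be its preimage. We apply the relative Kawamata--Viehweg vanishing theorem twice:
\begin{itemize}
\item Over $X_2$ we have $-\lfloor B_3\rfloor\equiv K_{X_3}+\{B_3\}$, and $(M',\{B_3\})$ is klt. So $R^1\mu_*\cO(-\lfloor B_3\rfloor)$ vanishes on $X_2'$.

\item Over $X$ we have $-\lfloor B_2\rfloor\equiv K_{X_2}+\{B_2\}-\Gamma_2$. The pair $(X_2,\{B_2\})$ is klt and $-\Gamma_2$ is nef over $X$. So $\rH^1(X_{2,V},\cO(-\lfloor B_2\rfloor))=0$.
\end{itemize}
Here braces denote fractional parts. Combining this with \eqref{eq:multiplier} and (B4), we get
\[\rH^0(M'_V,\cO(-\lfloor B_3\rfloor))=\cJ(V),\qquad \rH^1(M'_V,\cO(-\lfloor B_3\rfloor))=0.\]

Define $\cJ^\hbar$ as the direct image of $\cO^\hbar(-\lfloor B_3\rfloor)$ from $\cM'$. It is an $\cA$-bimodule, and by Lemma \ref{lm:lift} it is a deformation of $\cJ$.

It remains to see that $\cJ^\hbar\subset\cA$. The negative part $G$ of $\lfloor B_3\rfloor$ is exceptional over $X$, so $\rH^0(M'_V,\cO(G))=\cO(V)$. Hence the inclusion
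\[\cA(V)\subset\rH^0(\cM'_V,\cO^\hbar(G))\]
is surjective modulo $\hbar$, and therefore it is an equality. The right-hand side contains $\cJ^\hbar(V)$.

Finally, $\cJ^\hbar\to\cA$ is injective modulo $\hbar$, so the quotient is a deformation of $\cO_X/\cJ$.

\emph{Centers.} The center $Y$ is the image of a component $F_i$ of $D$. The sheaf $\cO^\hbar/\cI_i$ is a deformation of the structure sheaf of the substack $\{u_i=0\}$. This substack is reduced, being generically reduced and Cohen--Macaulay, and its coarse space is $F_i\cap M$.

Let $P_Y$ be the kernel of the map from $\cA$ to the direct image of $\cO^\hbar/\cI_i$. Put
\[C=\rH^0(\cM_V,\cO^\hbar/\cI_i).\]
The complement of $F_i\cap M$ in $F_i$ has codimension at least $3$. By Lemma \ref{lm:lift}, the algebra $C/\hbar$ embeds into the ring of functions on the normalization of $F_{i,V}$. Since $F_i\to Y$ is proper, we obtain:
\begin{equation}\label{eq:finite}
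\text{$C/\hbar$ is a domain which contains $\cO(Y\cap V)$ and is finite over it.}
\end{equation}

Therefore $C$ is a domain, and so is its subalgebra $B=\cA(V)/P_Y(V)$. Both are torsion-free over $\C[[\hbar]]$.

By completeness $\cA(V)$ is noetherian and $C$ is a finitely generated $\cA(V)$-module. The Artin--Rees lemma for the central element $\hbar$ gives $B\cap\hbar^NC\subset\hbar B$ for some $N$. So $B/\hbar$ is a subquotient of $C/\hbar^N$, and it is annihilated by a power of the ideal of $Y$. It also surjects onto $\cO(Y\cap V)$. This finishes the proof. \qed

\section{Noncommutative projective spaces}

In this section $n\geq 2$. A \emph{graded deformation} is a graded $\C[[\hbar]]$-algebra $A$, free of finite rank in each degree, with $A/\hbar=\C[x_0,\dots,x_n]$. Its commutator defines a quadratic Poisson bracket.

A \emph{point module} is a graded right module which is generated in degree $0$ and has rank one in each non-negative degree. The \emph{point scheme} of $A$ is the scheme over $\C((\hbar))$ which parametrizes the point modules of $A[\hbar^{-1}]$. We recall its construction in Section \ref{sect:components}.

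\subsection{Point modules}

A quadratic bracket induces a Poisson structure $\pi$ on $\bP^n$. It also induces Poisson vector fields $\zeta_\alpha=\{x_\alpha,-\}/x_\alpha$ on the standard affine charts, which satisfy
\begin{equation}\label{eq:cocycle}
\zeta_\alpha-\zeta_\beta=\pi^\sharp d\log(x_\alpha/x_\beta).
\end{equation}

\begin{defn}
A logarithmic modification of $\bP^n$ is \emph{graded} if the $\zeta_\alpha$ are logarithmic along its boundary.
\end{defn}

For instance, suppose a smooth curve has abelian conormal Lie algebra and the cone over it is Poisson. Then its blow-up is a graded logarithmic modification.

\begin{prop}\label{prop:points}
Suppose a quadratic bracket has a graded logarithmic modification with a center $Y$ of dimension one. Then it is the bracket of a graded deformation whose point scheme is infinite.
\end{prop}
\begin{proof}
By Proposition \ref{prop:models} we may assume that the modification $(X_3,D)$ is $\Q$-factorial and terminal. Let $N$ and $N_3$ be the total spaces of $\cO(-1)$ on $\bP^n$ and on $X_3$.

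The quadratic bracket makes $N$ a smooth Poisson variety with $\rH^2(N,\cO)=0$. The variety $N_3$ is a $\Q$-factorial terminal logarithmic modification of $N$. Its boundary consists of the zero section $F_0$ and the preimage of $D$. Apply Section \ref{sect:root} to it and put
\[A=\bigoplus_{j\geq 0}\rH^0(\cM,\cI_0^{2j}/\cI_0^{2j+1}).\]

The reduction of the $j$-th sheaf descends to $\cO(j)$ on an open subset of $X_3$ whose complement has codimension at least $4$. By (B4) and Lemma \ref{lm:lift}, $A$ is a graded deformation. Its bracket is the leading term along $F_0$ of the given bracket. Since the given bracket is homogeneous, the two coincide.

Let $F_1$ be the preimage of a component of $D$ with image $Y$. We may assume that $V=\{x_0\neq0\}\subset\bP^n$ meets $Y$. Consider the graded algebra
\[C_\bullet=\bigoplus_{j\geq 0}\rH^0\big(\cM_V,\cI_0^{2j}/(\cI_0^{2j+1}+\cI_1\cI_0^{2j})\big).\]
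It receives a homomorphism from $A$. If $\tilde x_0\in A_1$ lifts $x_0$, then $C_j=C_0\tilde x_0^j$ is a free $C_0$-module of rank one. As in \eqref{eq:finite}, $C_0/\hbar$ is a domain which is a finite extension of $\cO(Y\cap V)$.

We claim that $C_0$ is commutative. Suppose that all commutators are divisible by $\hbar^e$, where $e\geq1$. Then $\hbar^{-e}[-,-]$ induces an alternating biderivation of $C_0/\hbar$. It vanishes, since this ring is a domain of dimension one. So all commutators are divisible by $\hbar^{e+1}$, and the claim follows by induction.

Each smooth point of $\Spec(C_0/\hbar)$ therefore lifts to a character $C_0\to\C[[\hbar]]$. Then $\C[[\hbar]]\otimes_{C_0}C_\bullet$ is a point module over $A$. Its reduction is the module of the corresponding point of $Y$. In this way we get infinitely many distinct points of the point scheme.
\end{proof}

\subsection{Components of the deformation space}\label{sect:components}

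Proposition \ref{prop:points} produces one deformation, whose higher-order terms we do not control. We will see that this is enough.

Let $\cP$ be the affine cone of quadratic Poisson brackets and let $\widehat{\cO}$ be its completed local ring at $0$. Kontsevich's formality morphism is equivariant for the general linear group. It therefore gives a graded algebra $A^{\mathrm{univ}}$ over $\widehat{\cO}$, free of finite rank in each degree, with the following property \cite{Ko1,Ko2}. Every graded deformation with bracket $\rho$ is isomorphic to the pullback of $A^{\mathrm{univ}}$ along an arc $\hbar\rho+O(\hbar^2)$ in $\cP$.

We say that a deformation \emph{belongs} to an irreducible component $\cP_0\subset\cP$ if this arc can be chosen in $\cP_0$. Every graded deformation belongs to some component.

\begin{thm}\label{thm:components}
Suppose that each bracket in a Zariski dense subset of $\cP_0$ has a graded logarithmic modification with a center of dimension one. Then every graded deformation belonging to $\cP_0$ has a point scheme of positive dimension.
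\end{thm}
\begin{proof}
The algebra $A^{\mathrm{univ}}$ is generated in degree one. Its relations of degree $d$ cut out a closed subscheme $\Pi_d\subset(\bP^n_{\widehat{\cO}})^d$, which parametrizes point modules truncated in degree $d$ \cite[Section 3]{ATV}.

The closed fiber of $\Pi_d$ is the diagonal. So the first projection $\Pi_d\to\bP^n_{\widehat{\cO}}$ is a closed immersion, by properness and Nakayama's lemma. The images form a decreasing sequence, which stabilizes to a closed subscheme $\Pi$. The fibers of $\Pi$ are the point schemes. By semicontinuity, the locus $T\subset\Spec\widehat{\cO}$ where they have positive dimension is closed.

Give $\cP_0$ its reduced structure and let $\phi$ be the restriction to $\cP_0$ of a function vanishing on $T$. Suppose that $\phi\neq0$, and let $\phi_d\in\C[\cP_0]$ be its lowest nonzero homogeneous part. Choose a bracket $\rho$ in the given dense subset which lies on no other component and satisfies $\phi_d(\rho)\neq0$.

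By Proposition \ref{prop:points} there is an arc $\hbar\rho'$ in $T$ with $\rho'(0)=\rho$. Since $\cP$ is a cone, $\rho'$ is an arc in $\cP$. It lies in a component through $\rho$, that is, in $\cP_0$. Thus
\[0=\phi(\hbar\rho')=\hbar^d\phi_d(\rho)+O(\hbar^{d+1}),\]
which is a contradiction. So $T$ contains every arc in $\cP_0$ through $0$.
\end{proof}

\subsection{Log Calabi--Yau brackets}

Let $\Delta\subset\bP^n$ be a hypersurface of degree $n+1$ such that $(\bP^n,\Delta)$ is log canonical. Its \emph{coregularity} is the dimension of the minimal strata of a dlt modification. For example, the union of the coordinate hyperplanes has coregularity $0$, and the union of two transverse quadrics in $\bP^3$ has coregularity $1$.

Such a pair need not have a log canonical center of dimension one, since strata may be contracted to points. Nevertheless, we have the following statement.

\begin{thm}\label{thm:CY}
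Suppose that $\Delta$ has coregularity at most one and that its equation generates a Poisson ideal for a quadratic bracket. Then this bracket has a graded logarithmic modification with a center of dimension one.
\end{thm}

Let $f\colon(X_2,E)\to(\bP^n,\Delta)$ be a dlt modification. It is a graded logarithmic modification by Proposition \ref{prop:models}, and $K_{X_2}+E\sim0$.

Let $Y$ be minimal among the positive-dimensional images of strata, and let $S$ be minimal among the strata with image $Y$. The smaller strata in $S$ map to a finite set $\Sigma\subset Y$. Put $S^\circ=S\setminus f^{-1}(\Sigma)$.

Since $K_{X_2}+E$ is Cartier, the different on $S$ is integral. It is therefore a sum of strata, and it vanishes on $S^\circ$. So $S^\circ$ has canonical singularities, and the Poincar\'e residue gives a generator $\Omega$ of its canonical sheaf.

The following lemma adapts a Hodge-theoretic argument used for compact symplectic leaves in \cite{DPPT1}.

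\begin{lm}\label{lm:rankzero}
The bivector $\pi$ vanishes on $Y$.
\end{lm}
\begin{proof}
Suppose $\pi$ has generic rank $2k>0$ on $Y$. The bivector $\pi$ and the vector fields $\zeta_\alpha$ are tangent to $S$, so we can form
\[\eta=\iota_{\pi^k}\Omega,\qquad \gamma_\alpha=k\,\iota_{\zeta_\alpha\wedge\pi^{k-1}}\Omega.\]
By (B5) these forms are regular on a resolution $\widetilde S$ of $S^\circ$, the form $\gamma_\alpha$ over the chart $x_\alpha\neq 0$. By \eqref{eq:cocycle}
\[\gamma_\alpha-\gamma_\beta=\pm\,d\log(x_\alpha/x_\beta)\wedge\eta,\]
so $c_1(\cO(1))\cup\eta=0$ in Hodge cohomology.

Let $W\subset\widetilde S$ be the preimage of the intersection of $2k-1$ general hyperplanes. They miss $\Sigma$, so $W$ is smooth and projective. The degree of $\eta$ is $\dim W-1$. For one more general hyperplane $H$ we get
\[\int_{W\cap H}\eta\wedge\overline{\eta}=\int_Wc_1(\cO(1))\wedge\eta\wedge\overline{\eta}=0.\]
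Hence $\eta$ restricts to zero on $W\cap H$.

On the other hand, for general affine linear functions $g_1,\dots,g_{2k}$ we have
\[\eta\wedge dg_1\wedge\dots\wedge dg_{2k}=\pm\,\pi^k(dg_1,\dots,dg_{2k})\,\Omega\neq0.\]
So $\eta$ is nonzero on a general level set of the $g_i$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:CY}]
Let $S\stackrel{q}\longrightarrow Y'\longrightarrow Y$ be the Stein factorization. We first show that functions on $Y'$ are Casimir functions on $S$.

Let $g$ be a local function on $\bP^n$. By Lemma \ref{lm:rankzero} its Hamiltonian vector field is tangent to a general fiber $\Phi$ of $q$. It is logarithmic along $E$, so it lifts to the line bundle of any Cartier divisor supported on $E$. Since $\bP^n$ is smooth, one such line bundle is $f$-ample \cite[Lemma 2.62]{KM}.

Thus the vector field belongs to the Lie algebra of a linear algebraic group acting on $\Phi$. But $\Phi$ has canonical singularities and trivial canonical class, so it is not uniruled. Hence the vector field vanishes on $\Phi$, and $g$ is a Casimir function on $S$. The same follows for functions on $Y'$, since they are algebraic over $\C(Y)$.

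Now consider the vector fields $\zeta_\alpha$ and the vector fields $Z_i$ of Section \ref{sect:strata}. Their action on Casimir functions does not depend on local choices, and $q_*\cO_S=\cO_{Y'}$. So they descend to global vector fields on $Y'$. These commute, since the brackets of the local vector fields are Hamiltonian.

Let $G\subset\mathrm{Aut}^0(Y')$ be the smallest algebraic subgroup whose Lie algebra contains them. It is connected and commutative.

By assumption $S$ contains a stratum of dimension at most one. Its image in $Y'$ is $G$-invariant. If this image is a point, then $G$ acts faithfully with a fixed point, so $G$ is linear. In that case Borel's fixed point theorem, applied to a Hilbert scheme of curves in $Y'$, gives a $G$-invariant curve. So in both cases there is a $G$-invariant irreducible curve $\Lambda\subset Y'$.

Apply Lemma \ref{lm:strata} to the pullback to $S$ of the ideal of $\Lambda$. We obtain a graded logarithmic modification with a boundary component whose image in $\bP^n$ is the image of $\Lambda$. This is a curve, because $Y'\to Y$ is finite.
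\end{proof}

\end{document}
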